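# Lapidus' lattice conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lapidus conjectured in 1993 that a self-similar set in $\mathbb R^d$ with the open set condition and dimension in $(d-1,d)$ is Minkowski measurable if and only if it is nonlattice. We disprove this. For every $d\ge 30000$ we construct a Minkowski measurable lattice self-similar set in $\mathbb R^d$ of dimension $d-\frac12$. In the other direction, we prove the lattice/nonlattice dichotomy for all totally disconnected self-similar sets in the plane with the open set condition.

## 1. Introduction

Write $|X|$ for the Lebesgue measure of a set $X$ and $X_\varepsilon$ for its closed $\varepsilon$-neighbourhood. A compact set $F\subset\mathbb R^d$ of Minkowski dimension $D$ is *Minkowski measurable* if $\varepsilon^{D-d}|F_\varepsilon|$ has a positive finite limit as $\varepsilon\to0$.

Let $F$ be the attractor of a finite system of at least two contracting similarities $S_i$, with ratios $r_i$. The *open set condition* (OSC) requires a nonempty bounded open set $O$ whose images $S_iO$ are disjoint subsets of $O$. Under OSC, $D$ is determined by $\sum r_i^D=1$. The system is *lattice* if the numbers $\log r_i$ generate a discrete subgroup of $\mathbb R$.

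Lapidus [La, Conjecture 3] conjectured that, under OSC and for $d-1<D<d$, the set $F$ is Minkowski measurable exactly when the system is nonlattice. See also [Ga, §5.2], and [KPW] for the extension to all non-integer $D$. The best previous results are the following.

* Nonlattice sets are Minkowski measurable in every dimension (Gatzouras [Ga]).
* The conjecture holds for $d=1$. After work in [La, Fa, LvF], the proof was completed by Kombrink and Winter [KW].
* Winter [Wi] expressed the Minkowski content through the generator of a self-similar tiling, with this conjecture as a motivation. Building on this and extending [LPW], Kombrink, Pearse and Winter [KPW] proved that lattice sets of non-integer dimension are not measurable if the parallel volume in the generator is piecewise polynomial.
* Freiberg and Lippold [FL1, FL2] proved non-measurability for certain families of planar Cantor dusts and $n$-flake dusts. They record the conjecture as open for $d\geq2$.

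Our main result is that the conjecture fails in its original range of dimensions.

**Theorem A.** *For every $d\ge30000$ there is a self-similar set $F\subset\mathbb R^d$ with the following properties.*

1. *It is generated by a system whose ratios are powers of $1/4$. The OSC holds with $O=\operatorname{int}T$, where $T$ is a convex polytope with $\partial T\subset F$.*
2. *Its dimension is $d-\frac12$.*
3. *It is Minkowski measurable.*

*Moreover, every system of similarities that generates $F$ and satisfies OSC is lattice.*

We also prove a positive result, which contains those of [FL1, FL2].

**Theorem B.** *Let $F\subset\mathbb R^2$ be the attractor of a lattice system with OSC. If $F$ is totally disconnected, then it is not Minkowski measurable. This applies in particular if the sets $S_iF$ are disjoint, or if $D<1$.*

The bound $30000$ is not optimized. We do not decide the general conjecture for $2\le d<30000$.

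**Idea of the construction.** As in [Wi, KPW], measurability means that a certain periodization of the volume function of the generator does not oscillate. This amounts to infinitely many conditions. We reduce them to a finite-dimensional linear problem.

We construct non-convex polyhedra, called rooms, such that linear combinations of their volume functions give arbitrary splines in the variable $\sqrt\varepsilon$ (§3, §4). To do so we encode polynomial equations by distance conditions, in the spirit of Mnëv's universality theorem [Mn]. We remove negative coefficients by adding further rooms. When these are spread over many scales, the oscillation they introduce is much smaller than the oscillation being cancelled, so iteration gives exact cancellation (§5). The resulting real coefficients become the heights of prisms (§6).

**Two standard facts.** For a finite word $\mathbf i$, let $S_{\mathbf i}$ be the corresponding composition and $r_{\mathbf i}$ its ratio. Assume OSC.

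**(F1)** The set $O$ can be chosen to meet $F$ [Sch]. Since $F\subset\overline O$, we have $F\cap S_{\mathbf i}O=S_{\mathbf i}(F\cap O)$ for every word $\mathbf i$.

**(F2)** If $r_i=r^{n_i}$ with positive integers $n_i$ of greatest common divisor $1$, then $u_j=r^{jD}\,\#\{\mathbf i:r_{\mathbf i}=r^j\}$ has a positive finite limit. This is the discrete renewal theorem [EFP].

In §§2–6 we fix $d\ge30000$ and put
$$D=d-\tfrac12,\qquad l=329,\qquad k=l+4=333,\qquad m=d-k-1 .$$
A number is *dyadic* if it lies in $\mathbb Z[1/2]$.

## 2. Reduction to a finite configuration

### Balanced functions

For an open set $U$, let $U[\varepsilon]$ be the set of points whose closed $\varepsilon$-ball lies in $U$. Put $W_U(\varepsilon)=|U[\varepsilon]|$. Then
$$(U\cap U')[\varepsilon]=U[\varepsilon]\cap U'[\varepsilon],\qquad W_{U\times U'}=W_UW_{U'},$$
and $W_U$ is additive over disjoint open sets.

For a bounded function $W$ on $[0,\infty)$ with $W(\varepsilon)-W(0)=O(\varepsilon)$, define
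$$\mathcal PW(s)=\sum_{j\in\mathbb Z}2^{-j}\bigl(W(0)-W(4^js^2)\bigr),\qquad s>0 .$$
The operator $\mathcal P$ is linear, and $\mathcal PW(2s)=2\,\mathcal PW(s)$. It sends $W(\cdot/\mu^2)$ to $(\mathcal PW)(\cdot/\mu)$. We call $W$ *balanced* if $\mathcal PW$ is a constant multiple of the function $\mathrm{id}(s)=s$. This property is invariant under scaling.

### Cells and tiles

Fix a power $K$ of $2$ so large that the simplex $\Delta=\{0\le X_m\le\dots\le X_1\le K\}\subset\mathbb R^m$ has inradius $r_\Delta>1$. Put
$$T'=\Delta\times[0,2]^k\subset\mathbb R^{d-1},\qquad T=T'\times[0,2]\subset\mathbb R^d .$$
The hyperplanes
$$X_i\in K\mathbb Z\ \ (i\le m),\qquad X_i\pm X_j\in2K\mathbb Z\ \ (i<j\le m),\qquad X_i\in2\mathbb Z\ \ (i>m)$$
cut $\mathbb R^d$ into congruent copies of $T$. For $\rho\in4^{\mathbb Z}$, the dilates of these copies by $\rho$ are the *cells of size $\rho$*. Each is the union of $4^d$ cells of size $\rho/4$, its children.

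Cells in $\mathbb R^{d-1}$, congruent to $\rho T'$, are defined in the same way. As in any locally finite hyperplane arrangement, the cells of a given size can be coloured black and white so that cells sharing a facet have different colours.

A *tile of size* $\rho\in4^{\mathbb Z}$ is any isometric copy of $\rho T$. Its *weight* is $\rho^D$. A *tiling* of a set is a representation as a finite union of tiles with disjoint interiors.

**Lemma 2.1.** *Suppose that $G\subset\operatorname{int}T$ is a nonempty open set, that $T\setminus G$ has a tiling of total weight less than $1/4$, and that $W_G$ is balanced. Then Theorem A holds.*

*Proof.* We first make the total weight equal to $1$. Subdividing a tile of size $\rho$ into its $4^d$ children increases the total weight by exactly $\rho^D$.

Subdivide one tile and then one of its children. The total weight is still less than $1$. Set aside one remaining child and one grandchild; these will not be subdivided again. Now take another tile of the smallest size present. Subdivide it, then its children one at a time, then its grandchildren one at a time, and so on.

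Since $4^D$ is an integer, the difference between $1$ and the total weight is always an integer multiple of the next increment. The total weight would tend to infinity, because each generation weighs twice as much as the previous one. So at some step the total weight equals $1$, and we stop there.

Let the similarities $S_i$ map $T$ onto the resulting tiles, and let $F$ be their attractor. The OSC holds with $\operatorname{int}T$, and $F$ has dimension $D$. Two consecutive powers of $1/4$ occur among the ratios, so (F2) applies with $r=1/4$.

We have $\partial T\subset\bigcup_iS_i\partial T$, and hence $\partial T\subset F$. Also $\partial G\subset\bigcup_i S_i\partial T\subset F$. The set $T\setminus F$ is the disjoint union of the open sets $S_{\mathbf i}G$, whose boundaries lie in $F$. Since $|F|=0$,
$$|F_\varepsilon|=O(\varepsilon)+\sum_{\mathbf i}r_{\mathbf i}^d\bigl(W_G(0)-W_G(\varepsilon/r_{\mathbf i})\bigr).$$
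With $\varepsilon=s^2$, this reads
$$\frac{|F_\varepsilon|}{\sqrt\varepsilon}=O(s)+\sum_{j\ge0}u_j\,\pi_j(s),\qquad \pi_j(s)=\frac{W_G(0)-W_G(4^js^2)}{2^js}\ge0 .$$
As $W_G$ is balanced, $\sum_{j\in\mathbb Z}\pi_j(s)$ is a constant $c$, and $c>0$ because $G\neq\emptyset$. For fixed $J$ we have $\sum_{j\le J}\pi_j(s)=O(s)$. Hence $|F_\varepsilon|/\sqrt\varepsilon\to c\lim_ju_j>0$, and $F$ is Minkowski measurable.

Finally, let $\{\psi_i\}$ be any OSC system generating $F$, with an open set $O$ that meets $F$. Then $O$ contains some $S_{\mathbf i}T$, and so it contains the closure of a bounded component $H$ of $\mathbb R^d\setminus F$. By (F1), every $\psi_i^nH$ is again such a component. The polyhedral set $G$ has finitely many components, so the diameters of the bounded components of $\mathbb R^d\setminus F$ lie in finitely many cosets of $4^{\mathbb Z}$. Therefore some positive power of the ratio of each $\psi_i$ lies in $4^{\mathbb Z}$, and $\{\psi_i\}$ is lattice. ∎

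The rest of the construction is contained in the following statement.

**Proposition 2.2.** *There are a finite nonempty set $\mathcal I$ and a constant $C$ with the following property. For every sufficiently small $\rho\in4^{\mathbb Z}$ there are closed axis-parallel boxes $B_\omega\subset\mathbb R^d$ and nonempty open sets $G_\omega\subset \operatorname{int}B_\omega$, for $\omega\in\mathcal I$, such that:*

* *(a) the side lengths of $B_\omega$ are dyadic and lie in $[1/C,C]$;*
* *(b) $B_\omega\setminus G_\omega$ has a tiling by at most $C\rho^{1-d}$ tiles of size $\rho$;*
* *(c) $\sum_\omega W_{G_\omega}$ is balanced.*

*Proof of Theorem A from Proposition 2.2.* Let $R$ be a large power of $4$ and put $\rho=R^{-2}$. Implied constants are independent of $R$.

Cut $RT=RT'\times[0,2R]$ along the last coordinate into slabs, one for each $\omega$, with volumes proportional to $|B_\omega|$. Consider the grid of translates of $B_\omega$ that has a vertex at the origin. The slab with index $\omega$ contains
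$$|RT|\Big/\sum_{\omega'}|B_{\omega'}|+O(R^{d-1})$$
boxes of this grid. Discard $O(R^{d-1})$ boxes so that the same number is retained for every $\omega$. Place a translate of $G_\omega$ in each retained box of type $\omega$. The union $G'$ of these translates has a balanced function $W_{G'}$. By (b), the remainder of the retained boxes has a tiling of weight $O(R^d\rho^{1/2})=O(R^{d-1})$.

Let $\Sigma$ be the closure of the part of $RT$ not covered by retained boxes. It has volume $O(R^{d-1})$. It meets only $O(R^{d-1})$ retained boxes, since such a box must have a grid neighbour that was not retained. By (a), $\Sigma$ is a union of cells of some small size. Tile it by the maximal cells of size at most $1$ that it contains.

There are $O(R^{d-1})$ such cells of size $1$. If a maximal cell has size $4^{-j}<1$, its parent meets the boundary of a retained box that meets $\Sigma$. So there are $O(R^{d-1}4^{j(d-1)})$ maximal cells of that size. This tiling of $\Sigma$ has weight $O(R^{d-1}\sum_j2^{-j})=O(R^{d-1})$.

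Thus $T\setminus R^{-1}G'$ has a tiling of weight $O(R^{d-1-D})=O(R^{-1/2})$. For large $R$, Lemma 2.1 applies. ∎

## 3. Rooms

From here until $n$ is fixed in §5, constants $C$ and the word "bounded" refer to bounds that depend only on $d$. Put
$$A=400^2,\qquad L=10^6,\qquad\Lambda=10L .$$
Let $\delta\in(0,1]$ be a parameter, the wall thickness.

### The base

Put $I_i=\{1,\dots,9\}\setminus\{i\}$ for $1\le i\le5$, and $I_i=\{1,\dots,9\}$ for $i=6,7,8$. We use coordinates $\xi=(x,y,z)\in\mathbb R^{108}$, where
$$x\in\mathbb R^9,\qquad y=(y_{ir})_{i\le 8,\ r\in I_i}\in\mathbb R^{67},\qquad z=(z_{ir})_{i\le8,\ r\le4}\in\mathbb R^{32}.$$
Let $Q$ be the open box
$$0<x_8<L,\qquad |x_r|<L\ \ (r\ne8),\qquad |y_{ir}|<2L,\qquad|z_{ir}|<2L .$$
For $1\le i\le 8$ define an obstacle
$$\mathcal O_i=\{\xi:\ -\delta\le x_r-y_{ir}\le0\ \ (r\in I_i),\quad -\delta\le z_{ir}\le0\ \ (r\le4)\},$$
and put $\Omega=Q\setminus\bigcup_i\mathcal O_i$.

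For fixed $i$, the linear forms $(x_r-y_{ir})/\sqrt2$ and $z_{ir}$ are orthonormal. At points where they are all nonnegative, we therefore have
$$2\operatorname{dist}(\xi,\mathcal O_i)^2=q_i(\xi):=\sum_{r\in I_i}(x_r-y_{ir})^2+2\sum_{r=1}^4z_{ir}^2. \tag{1}$$

### The fibres

Write $\mathbb R^m=\mathbb R^{108}\times(\mathbb R^2)^{108}\times\mathbb R^p$, where $p=m-324=d-658$. Let $c\in[-L,L]^{108}$ have dyadic coordinates. We define open convex polytopes $P_{c,\tau}\subset\mathbb R^m$ by the following conditions.

* The first $108$ coordinates satisfy $\xi\in Q$.
* The $\nu$-th pair $(v,v')$ satisfies $|v|+|v'|<\Lambda$. In addition we choose one of three options: no further condition, or $v+(\xi_\nu-c_\nu)<\Lambda$, or $v-(\xi_\nu-c_\nu)<\Lambda$.
* Each of the last $p$ coordinates $t$ satisfies $-\Lambda<t<\Lambda+\theta$, where $\theta$ is chosen from $\{0,1,\xi_1,\dots,\xi_{108}\}$.

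The index $\tau$ records all the choices and ranges over a fixed finite set. Every defining inequality has the form $\pm X_i<\gamma$ or $\pm X_i\pm X_j<\gamma$, with $\gamma$ dyadic. Passing to $P_{c,\tau}[\varepsilon]$ lowers $\gamma$ by $\varepsilon$ or by $\sqrt2\,\varepsilon$, respectively.

Let $0\le\varepsilon\le A$ and $\xi\in Q[\varepsilon]$. The volume $w_{c,\tau}(\xi,\varepsilon)$ of the fibre of $P_{c,\tau}[\varepsilon]$ over $\xi$ is a product. The $\nu$-th pair ranges over a square, possibly with one corner cut off. With $\alpha=2(\Lambda-\sqrt2\varepsilon)^2$, it contributes one of the factors
$$\alpha,\qquad\alpha-(\xi_\nu-c_\nu)_+^2,\qquad\alpha-(c_\nu-\xi_\nu)_+^2 . \tag{2}$$
Each of the last $p$ coordinates contributes one of the factors
$$2\Lambda-2\varepsilon,\qquad2\Lambda+1-2\varepsilon,\qquad2\Lambda+\xi_\nu-(1+\sqrt2)\varepsilon\quad(\nu\le108). \tag{3}$$

The sum of the three functions (2) is a polynomial, and the difference of the first two is $(\xi_\nu-c_\nu)_+^2$. The functions (3) span all affine functions of $(\xi,\varepsilon)$. This gives two properties.

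**(P1)** The sum $\sum_\tau w_{c,\tau}$ is a polynomial in $(\xi,\varepsilon)$ of degree at most $m-108$, with bounded coefficients.

**(P2)** If $\Pi(\xi,\varepsilon)$ is a polynomial of degree at most $p$, then
$$\Pi\cdot\prod_{\nu=1}^{108}(\xi_\nu-c_\nu)_+^2=\sum_\tau b_\tau w_{c,\tau},$$
with real numbers $b_\tau$ that depend linearly on $\Pi$ and do not depend on $c$.

### Rooms and their volume functions

Let $P^+_{c,\tau}$ be the closed polytope obtained by replacing each condition "$<\gamma$" by "$\le\gamma+\delta$". Define open subsets of $\mathbb R^m$ by
$$X_{c,\tau}=(-2\Lambda,2\Lambda)^m\setminus P^+_{c,\tau},$$
$$U^0_{c,\tau}=X_{c,\tau}\cup P_{c,\tau},\qquad U^1_{c,\tau}=X_{c,\tau}\cup\bigl(P_{c,\tau}\cap(\Omega\times\mathbb R^{m-108})\bigr).$$
Both $U^0_{c,\tau}$ and $U^1_{c,\tau}$ fill the cube up to thin walls. For $0\le\varepsilon\le A$,
$$W_{U^0_{c,\tau}}=W_{X_{c,\tau}}+\int_{Q[\varepsilon]}w_{c,\tau}\,d\xi,\qquad W_{U^1_{c,\tau}}=W_{X_{c,\tau}}+\int_{\Omega[\varepsilon]}w_{c,\tau}\,d\xi. \tag{4}$$

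For $\sigma\in\{0,1\}$ and $a\in\{65,\dots,65+k\}$, we call $U^\sigma_{c,\tau}\times(0,2a^2)^k\subset\mathbb R^{d-1}$ a *room*. Its volume function is
$$Z^{\sigma,\tau}_{c,a}(\varepsilon)=W_{U^\sigma_{c,\tau}}(\varepsilon)\,(2a^2-2\varepsilon)_+^k .$$
Since $a<400$, this function vanishes for $\varepsilon\ge A$.

**Lemma 3.1.** *The sum $\overline Z_{c,a}=\sum_{\sigma,\tau}Z^{\sigma,\tau}_{c,a}$ has the form $\Pi(\varepsilon)(a^2-\varepsilon)_+^k$. Here $\Pi$ is a polynomial of degree at most $m$, whose coefficients are bounded uniformly in $c$, $a$ and $\delta$.*

*Proof.* It suffices to consider $\varepsilon\le A$. There we have
$$W_{X_{c,\tau}}(\varepsilon)=(4\Lambda-2\varepsilon)^m-|(P^+_{c,\tau})_\varepsilon| .$$
By Steiner's formula, this is a polynomial of degree at most $m$ with bounded coefficients. By (4), it remains to integrate the polynomial in (P1) over $Q[\varepsilon]$ and over $\Omega[\varepsilon]$. The box $Q[\varepsilon]$ presents no difficulty.

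For $\Omega[\varepsilon]$, fix $x$ and integrate separately over the eight groups of variables $(y_{i\bullet},z_{i\bullet})$. The $i$-th group ranges over a cube of half-side $2L-\varepsilon$, with the set
$$\tfrac12\sum_{r\in I_i}\operatorname{dist}(x_r-y_{ir},[-\delta,0])^2+\sum_{r\le4}\operatorname{dist}(z_{ir},[-\delta,0])^2\le\varepsilon^2$$
removed. This set lies entirely inside the cube, because $L+1+\sqrt2A<2L-A$. It splits into finitely many pieces. Each piece is the product of a face of a cube of side $\delta$ and the $\varepsilon$-dilate of an orthant of a fixed ellipsoid, translated by a vector that is linear in $(x,\delta)$.

Each integration therefore takes polynomials to polynomials in $\varepsilon$, $\delta$ and the remaining variables. It raises the degree by at most the number of variables integrated. The same holds for the final integration over the box in which $x$ ranges. ∎

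## 4. Splines in $\sqrt\varepsilon$ as combinations of rooms

Let $\mathcal B$ be the finite-dimensional space of $C^{k-1}$ functions on $\mathbb R$ that vanish outside $[3,5]$ and are polynomials of degree at most $2d$ on $[3,4]$ and on $[4,5]$.

**Proposition 4.1.** *Let $n\ge16$ be a power of $2$. Let $j\in\mathbb Z$ satisfy $[\frac{j+3}n,\frac{j+5}n]\subset[32,65]$, and let $\beta\in\mathcal B$. There are real numbers $b^{\sigma,\tau}_{c,a}$, independent of $\delta$ and only finitely many of them nonzero, such that*
$$\sum b^{\sigma,\tau}_{c,a}\,Z^{\sigma,\tau}_{c,a}(\varepsilon)=\beta(n\sqrt\varepsilon-j)\quad(\varepsilon\ge0),\qquad\sum|b^{\sigma,\tau}_{c,a}|\le Cn^{l-1}\|\beta\|_\infty .$$

*Proof.* Assume $\|\beta\|_\infty\le1$. Write $\varepsilon=s^2$ with $s>0$, and put $u=ns-j$. The case $\varepsilon=0$ follows by continuity.

**Step 1: a curve cut out by spheres.** Define polynomials on $\mathbb R^9$ by
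$$\begin{aligned}
g_1&=x_1^2-x_8,& g_2&=x_2^2-2x_7,& g_3&=x_3^2-2x_7+4,& g_4&=x_4^2-x_5,\\
g_5&=x_5^2-x_6,& g_6&=\tfrac12(x_2+x_3)-x_1,& g_7&=\tfrac1n(x_4+j)-x_1,& g_8&=0 .
\end{aligned}$$
For an integer $\kappa\in[100,100+l]$ put
$$f_0(x)=x_8,\qquad f_i(x)=|x|^2+\kappa-g_i(x)\quad(1\le i\le8).$$
Completing squares gives $f_i=\sum_{r\in I_i}(x_r-y^*_{ir})^2+\kappa_i$ for $i\geq1$, with dyadic numbers $y^*_{ir}\in[-1,\frac12]$ and $\kappa_i\in(0,429]$. By Lagrange's four-square theorem, $\kappa_i=2\sum_{r\le4}(z^*_{ir})^2$ with dyadic $z^*_{ir}\in[0,15]$. Thus
$$f_i(x)=q_i(x,y^*,z^*)\qquad(1\le i\le8). \tag{5}$$

The map $f=(f_0,\dots,f_8)$ is injective on $(0,\infty)^9$. Indeed, $f(x)$ determines $x_8$ and all the values $g_i=f_8-f_i$. These determine in turn $x_1$; then $x_2+x_3$ and $x_2^2-x_3^2$, hence $x_2$, $x_3$ and $x_7$; then $x_4$, $x_5$ and $x_6$. Finally $f_8$ determines $x_9$. The same triangular structure gives
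$$|\det Df|=8J/n,\qquad J(x)=x_1(x_2+x_3)x_9 .$$
So $f$ is a diffeomorphism of $(0,\infty)^9$ onto an open set.

A positive solution of $f(x)=(\varepsilon,2\varepsilon^2,\dots,2\varepsilon^2)$ must be
$$x(s)=\Bigl(s,\ s+\tfrac1s,\ s-\tfrac1s,\ u,\ u^2,\ u^4,\ \tfrac12\bigl(s+\tfrac1s\bigr)^2,\ s^2,\ \sqrt{Y(s)-\kappa}\Bigr).$$
Here $Y(s)$ is $2s^4$ minus the sum of the squares of the first eight coordinates, and does not depend on $\kappa$.

If $u\in[3,5]$, then $s\in[32,65]$ and
$$Y(s)\ge\tfrac34s^4-4s^2-2-(5^2+5^4+5^8)>3\cdot10^5 .$$
In this case the solution exists and lies in $[3,6000]^9$.

**Step 2: evaluation on the curve as an integral.** We can write
$$\beta(u)=\sum_{i=3}^5(u-i)_+^k\,\pi_i(u,u^4),$$
where the $\pi_i$ are polynomials in two variables, of degree at most $d/2+3$ and with bounded coefficients. Fix a $C^{k-1}$ piecewise polynomial $\chi$, of degree at most $2k-1$ and with integer knots, that equals $1$ on $[3,6000]$ and $0$ outside $[2,6001]$. Put
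$$\Gamma_0(x)=\Bigl(\frac{(x_2-x_3)^2}8\Bigr)^{2l}\ \prod_{r=1}^9\chi(x_r)\ \sum_{i=3}^5(x_4-i)_+^k\,\pi_i(x_4,x_6).$$

Let $\Gamma=(J^{2l}\Gamma_0)\circ f^{-1}$, extended by zero. This is a compactly supported $C^{k-1}$ function on $\mathbb R^9$. At $x(s)$ we have $J=2s^2x_9$ and $(x_2-x_3)^2/8=1/(2s^2)$. By Step 1, for all $s>0$,
$$\Gamma(\varepsilon,2\varepsilon^2,\dots,2\varepsilon^2)=(Y(s)-\kappa)^l\beta(u).$$
Both sides vanish if $u\notin[3,5]$.

We use Taylor's formula in the following form. If $\varphi\in C^{N+1}(\mathbb R)$ vanishes near $+\infty$, then
$$\varphi(t)=\frac{(-1)^{N+1}}{N!}\int_t^\infty(t'-t)^N\varphi^{(N+1)}(t')\,dt'. \tag{6}$$
If $\varphi$ has compact support, the same integral taken over all of $\mathbb R$ is zero.

Apply this to $\Gamma$, with $N=0$ in the first variable and $N=40$ in the other eight. This uses $1+8\cdot41=l$ derivatives. Then change variables back to $x$.

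By Cramer's rule, $\partial/\partial f_i=nJ^{-1}\mathcal V_i$. Here $\mathcal V_i$ is a vector field whose components are polynomials of degree at most $8$ with bounded coefficients. Hence
$$\frac{\partial}{\partial f_i}(J^N\varphi)=nJ^{N-2}\bigl(N(\mathcal V_iJ)\varphi+J\,\mathcal V_i\varphi\bigr).$$
So the factor $J^{2l}$ absorbs all denominators produced by the $l$ derivatives. Including the Jacobian $8J/n$, we obtain
$$(Y(s)-\kappa)^l\beta(u)=n^{l-1}\int_{x_8>\varepsilon}\Theta(x)\prod_{i=1}^8(f_i(x)-2\varepsilon^2)_+^{40}\,dx, \tag{7}$$
$$0=\int_{x_8>\varepsilon}\Theta(x)\prod_{i=1}^8(f_i(x)-2\varepsilon^2)^{40}\,dx. \tag{8}$$
Here $\Theta$ is a linear combination of derivatives of $\Gamma_0$ of order at most $l$. The multipliers in this combination are polynomials of degree at most $11l+3$ with bounded coefficients.

**Step 3: making the centres of the spheres variable.** Write $\eta=(y,z)\in\mathbb R^{99}$ and $\eta^*=(y^*,z^*)$. Put
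$$H(\xi,\varepsilon)=\prod_{\nu=1}^{99}(1+\eta^*_\nu-\eta_\nu)_+^5\ \prod_{i=1}^8(q_i(\xi)-2\varepsilon^2)^{40},$$
$$w(\xi,\varepsilon)=\bigl(-\tfrac12\bigr)^{99}\,\Theta(x)\prod_{\nu=1}^{99}(\eta_\nu-\eta^*_\nu)_+^2\cdot\partial_{\eta_1}^3\cdots\partial_{\eta_{99}}^3H .$$
By (5), and (6) with $N=2$, the integral $\int w\,d\eta$ is the integrand of (8).

Let $\mathbf 1$ be the indicator function of the set where $q_i>2\varepsilon^2$ for all $i$. Each $q_i$ involves at most $13$ of the variables $\eta_\nu$, so its factor in $H$ receives at most $39$ derivatives. Consequently the same mixed derivative of $\mathbf 1H$ is continuous, and equals $\mathbf 1$ times that of $H$. Applying (6) to $\mathbf 1H$ shows that $\int\mathbf 1w\,d\eta$ is the integrand of (7).

On the support of $w$ we have $x\in[2,6001]^9$ and $\eta^*_\nu\le\eta_\nu\le\eta^*_\nu+1$. In particular $y_{ir}\le\frac32<x_r$ and $z_{ir}\ge0$, so (1) holds there. Moreover, all faces of $Q$ other than $x_8=0$ are at distance greater than $A$ from this support. Therefore, for $0<\varepsilon\le A$ and every $\delta$, equations (7) and (8) say that
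$$n^{l-1}\int_{\Omega[\varepsilon]}w\,d\xi=(Y(s)-\kappa)^l\beta(u),\qquad\int_{Q[\varepsilon]}w\,d\xi=0. \tag{9}$$

**Step 4: expansion in fibre volumes.** By the Leibniz rule, $w$ is a sum of boundedly many terms of the form
$$\text{polynomial}(\xi,\varepsilon)\cdot\prod_{\nu=1}^{108}\varphi_\nu(\xi_\nu).$$
For the $x$-variables, $\varphi_\nu(t)$ is a derivative of order at most $l$ of $\chi(t)$ or of $\chi(t)(t-i)_+^k$. For the $\eta$-variables, it has the form $(t-t_0)_+^2(1+t_0-t)_+^N$, where $2\le N\le5$ and $t_0$ is a coordinate of $\eta^*$.

Each $\varphi_\nu$ is thus a compactly supported $C^1$ piecewise polynomial with dyadic knots in $[-L,L]$. Such a function is a sum, over its knots $t_0$, of $(t-t_0)_+^2$ times a polynomial, and this representation does not increase the degree. All coefficients are bounded. The total degree of each term is at most
$$(11l+3)+\bigl(4l+9(2k-1)+k+\tfrac d2+3\bigr)+(7\cdot99+8\cdot80)=12592+\tfrac d2\le p .$$

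By (P2), $w=\sum b_{c,\tau}w_{c,\tau}$ on $Q[\varepsilon]$, where the sum is finite and $\sum|b_{c,\tau}|\le C$. Now (4) and (9) give
$$(Y(s)-\kappa)^l\beta(u)=n^{l-1}\sum b_{c,\tau}\bigl(W_{U^1_{c,\tau}}-W_{U^0_{c,\tau}}\bigr)(\varepsilon)\qquad(0<\varepsilon\le A). \tag{10}$$

**Step 5: removing the extra factor.** Take the $l$-th finite difference of the identities (10) over $\kappa=100,\dots,100+l$. The left side becomes $\pm l!\,\beta(u)$.

The $k+1$ polynomials $(2a^2-2\varepsilon)^k$, for $65\le a\le65+k$, form a basis of the polynomials of degree at most $k$. Choose numbers $\lambda_a$ with $\sum_a\lambda_a(2a^2-2\varepsilon)^k\equiv1$, and multiply our identity by $\sum_a\lambda_a(2a^2-2\varepsilon)_+^k$. This multiplier vanishes for $\varepsilon\geq A$. It equals $1$ for $\varepsilon\le65^2$, and hence wherever $\beta(u)\ne0$. The proposition follows. ∎

## 5. Exact cancellation with nonnegative coefficients

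Let $n\ge16$ be a power of $2$. Let $E_n$ be the space of $C^{k-1}$ functions $e:(0,\infty)\to\mathbb R$ that satisfy $e(2s)=2e(s)$ and are polynomials of degree at most $2d$ on each interval $[\frac jn,\frac{j+1}n]\subset[32,64]$. We give it the norm $\|e\|=\max_{[32,64]}|e|$. This space is finite-dimensional and contains $\mathrm{id}$. Put
$$\mathcal M_n=(\tfrac12,2)\cap\tfrac{16}n\mathbb Z .$$

**Lemma 5.1.** *Let $Z(\varepsilon)=\Pi(\varepsilon)(\lambda^2-\varepsilon)_+^k$, where $\deg\Pi\le m+1$. Suppose that $\lambda=1$, or that $\lambda=\mu a$ with $\mu\in\mathcal M_n$ and $a\in\{65,\dots,65+k\}$. Then $\mathcal PZ\in E_n$.*

*Proof.* Restrict $s$ to a compact subinterval of $(0,\infty)$. The terms of $\mathcal PZ$ with large $j$ are constants and form a geometric series. The terms with very negative $j$ are polynomials of degree at most $2d$ whose coefficients are $O(2^j)$. Each of the finitely many remaining terms is a $C^{k-1}$ piecewise polynomial of degree at most $2d$, with its only knot at $2^{-j}\lambda$. The knots that fall in $[32,64]$ lie in $\frac1n\mathbb Z$, because $\lambda\in\frac{16}n\mathbb Z$ and $\lambda<800$. ∎

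For $\omega=(c,a,\mu,\sigma,\tau)$ with $\mu\in\mathcal M_n$, define the dilated room and its volume function by
$$U_\omega=\mu^2\bigl(U^\sigma_{c,\tau}\times(0,2a^2)^k\bigr),\qquad W_\omega(\varepsilon)=W_{U_\omega}(\varepsilon)=\mu^{2(d-1)}Z^{\sigma,\tau}_{c,a}(\varepsilon/\mu^2).$$
Call a set of indices $\omega$ *complete* if it is closed under changing $\sigma$ and $\tau$.

**Proposition 5.2.** *There are $n$, a finite complete set $\mathcal I$ and a constant $C_1$ with the following property. For every $\delta\in(0,1]$ and every $e\in E_n$ there are numbers $h_\omega\in[0,C_1\|e\|]$ such that*
$$\mathcal P\Bigl(\sum_{\omega\in\mathcal I}h_\omega W_\omega\Bigr)-e\in\mathbb R\cdot\mathrm{id}.$$

*Proof.* Let $e\in E_n$ with $\|e\|\le1$.

**Step 1: an exact solution with signed coefficients.** By equivalence of norms on polynomials of degree at most $2d$, we have $|e^{(i)}|\le Cn^i$ on $[32,128]$ for $i<k$. Let $e_0$ equal $0$ on $(0,32]$ and $e$ on $[32+\frac1n,\infty)$. In between, let it be the Hermite interpolant of degree at most $2k-1$ that makes $e_0$ of class $C^{k-1}$. Put
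$$\phi(s)=2e_0(s/2)-e_0(s).$$
Then $\phi$ is a $C^{k-1}$ piecewise polynomial of degree at most $2d$, with knots in $\frac1n\mathbb Z$. It is supported in $[32,64+\frac2n]$ and satisfies $|\phi|\le C$. By telescoping, $\sum_{j\in\mathbb Z}2^{-j}\phi(2^js)=-e(s)$. Thus $\mathcal P$ maps the function $\varepsilon\mapsto\phi(\sqrt\varepsilon)$ to $e$.

At each grid point, subtract from $\phi$ the Hermite spline that is supported on the two adjacent intervals and has the same derivatives of order less than $k$ at that point. The remainder splits into $C^{k-1}$ pieces supported on single intervals. So $\phi(s)=\sum_j\beta_j(ns-j)$, with $O(n)$ terms as in Proposition 4.1 and $\|\beta_j\|_\infty\le C$. That proposition gives coefficients, independent of $\delta$, with
$$\mathcal P\Bigl(\sum b^{\sigma,\tau}_{c,a}Z^{\sigma,\tau}_{c,a}\Bigr)=e,\qquad\sum|b^{\sigma,\tau}_{c,a}|\le Cn^l. \tag{11}$$

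**Step 2: an approximate solution with nonnegative coefficients.** Fix $\psi\in C_c^\infty((\frac12,2))$ with $\psi\ge0$ and $\sum_{j\in\mathbb Z}\psi(2^j\mu)=1$ for all $\mu>0$. Then $\psi(1)=1$. Put $\gamma_{c,a}=\sum_{\sigma,\tau}|b^{\sigma,\tau}_{c,a}|$ and
$$W^{e}(\varepsilon)=\sum b^{\sigma,\tau}_{c,a}Z^{\sigma,\tau}_{c,a}(\varepsilon)+\sum_{c,a}\gamma_{c,a}\sum_{\mu\in\mathcal M_n}\psi(\mu)\,\overline Z_{c,a}(\varepsilon/\mu^2).$$
The terms with $\mu=1$ dominate the negative coefficients. So $W^e$ is a finite nonnegative combination of the $W_\omega$, with coefficients independent of $\delta$. By (11) and Lemmas 3.1 and 5.1, $\mathcal PW^e\in E_n$.

Let $g=\mathcal P\overline Z_{c,a}$. By Lemma 3.1 and linearity, the derivatives of $g$ of order less than $k$ are bounded on $[16,128]$, uniformly in $c$, $a$ and $\delta$. Hence, for $s\in[32,64]$, the function $\mu\mapsto\psi(\mu)g(s/\mu)$ has Fourier transform $O(|\zeta|^{1-k})$ at frequency $\zeta$. Poisson summation gives
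$$\sum_{\mu\in\mathcal M_n}\psi(\mu)g(s/\mu)=\frac n{16}\int_0^\infty\psi(\mu)g(s/\mu)\,d\mu+O(n^{2-k}).$$
The function $g(t)/t$ is invariant under $t\mapsto2t$. By the choice of $\psi$, the integral equals $s\int_1^2g(t)t^{-2}\,dt$, which is a multiple of $\mathrm{id}$. Therefore, uniformly in $\delta$,
$$\operatorname{dist}\bigl(\mathcal PW^e-e,\ \mathbb R\cdot\mathrm{id}\bigr)\le Cn^{l+2-k}=Cn^{-2}. \tag{12}$$

**Step 3: iteration.** Fix $n$ so large that the right side of (12) is at most $\frac14$. Choose a finite $\frac14$-net $e_1,e_2,\dots$ in the unit ball of $E_n$. Let $\mathcal I$ be a finite complete set that contains all indices occurring in the functions $W^{e_i}$.

Work in $E_n/\mathbb R\cdot\mathrm{id}$ with the quotient norm. For every $\delta$, each element of the unit ball is within $\frac12$ of one of the elements $\mathcal PW^{e_i}$. Apply this repeatedly to twice the remainder. It follows that each element of the unit ball has the form $\sum_{t\ge0}2^{-t}\,\mathcal PW^{e_{i(t)}}$. This is a nonnegative combination of the finitely many $\mathcal PW^{e_i}$, with coefficients summing to $2$. The proposition follows by homogeneity. ∎

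## 6. Proof of Proposition 2.2

Fix $n$ and $\mathcal I$ as in Proposition 5.2. Constants may now depend on them, but not on $\rho$. Let $\rho\in4^{\mathbb Z}$ be small and take $\delta=2Kn^2\rho$.

**Cross-sections.** For $\omega\in\mathcal I$, enclose $U_\omega$ in the box
$$B'_\omega=\mu^2\bigl([-2\Lambda-\delta,2\Lambda+\delta]^m\times[-\delta,2a^2+\delta]^k\bigr).$$
The closed set $B'_\omega\setminus U_\omega$ is formed by the outer shell of the box, the shell between $P_{c,\tau}$ and $P^+_{c,\tau}$, and, if $\sigma=1$, the obstacles inside $P^+_{c,\tau}$. It is the closure of its interior and has volume $O(\rho)$.

Its boundary lies in hyperplanes $X_i=\gamma$, or $X_i\pm X_j=\gamma$ with $i<j\le m$. Each $\gamma$ is a fixed dyadic number plus an integer multiple of $\mu^2\delta=2K(\mu n)^2\rho$. For small $\rho$, all these numbers lie in $2K\rho\mathbb Z$.

So $B'_\omega\setminus U_\omega$ is a union of cells of size $\rho$ in $\mathbb R^{d-1}$, which we call *wall cells*. The other cells of that size in $B'_\omega$ are *free cells*. Let $N_\omega$ be their number, and put $N=\sum_\omega N_\omega=O(\rho^{1-d})$. The interior of a cell has volume function
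$$W_*(\varepsilon)=\rho^{d-1}W_{\operatorname{int}T'}(\varepsilon/\rho),\qquad W_{\operatorname{int}T'}(\varepsilon)=|\Delta|(1-\varepsilon/r_\Delta)^m(2-2\varepsilon)_+^k .$$

**Heights.** We claim that there are numbers $h_\omega\in[8A,C]$ such that
$$W(\varepsilon)=\sum_{\omega\in\mathcal I}(h_\omega-2\varepsilon)W_\omega(\varepsilon)+N(4\rho-2\varepsilon)W_*(\varepsilon) \tag{13}$$
is balanced and $\sum_\omega N_\omega h_\omega\in2\rho\mathbb Z$.

Start with all $h_\omega=8A$. Since $\mathcal I$ is complete, Lemmas 3.1 and 5.1 show that $\mathcal P$ maps the first sum in (13) to a bounded element of $E_n$. Since $\sqrt\rho\in2^{\mathbb Z}$, it maps the last term to $N\rho^{d-1/2}\,\mathcal PZ_*$, where $Z_*=(4-2\varepsilon)W_{\operatorname{int}T'}$. This also is a bounded element of $E_n$, by Lemma 5.1. By Proposition 5.2, we can increase the $h_\omega$ by bounded amounts so that $W$ becomes balanced.

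The same argument, started from $\sum_\omega W_\omega$, gives numbers $h^*_\omega\in[1,C]$ for which $\sum h^*_\omega W_\omega$ is balanced. Replacing $h_\omega$ by $h_\omega+th^*_\omega$ keeps $W$ balanced. A suitable $t\in[0,2\rho]$ gives $\sum N_\omega h_\omega\in2\rho\mathbb Z$. This proves the claim.

**Holes.** The heights $h_\omega$ are real numbers, so the prisms $U_\omega\times(0,h_\omega)$ need not fit the grid. We compensate with one small hole above each free cell.

For each free cell $V$ of $B'_\omega$, choose $\ell_V\in[2\rho,4\rho)$ with $h_\omega+\ell_V\in2\rho\mathbb Z$. The sum of the $\ell_V$ over all $\omega$ and $V$ is a multiple of $2\rho$ in $[2\rho N,4\rho N)$. Increase some of the $\ell_V$ by $2\rho$ so that this sum becomes exactly $4\rho N$. Now $2\rho\le\ell_V<6\rho$.

Put $t_V=h_\omega+2\rho$ if $V$ is black, and $t_V=h_\omega+10\rho$ if $V$ is white. Choose $H_\omega\in2\rho\mathbb Z\cap[h_\omega+18\rho,h_\omega+20\rho)$, and define
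$$B_\omega=B'_\omega\times[-2\rho,H_\omega],\qquad G_\omega=\bigl(U_\omega\times(0,h_\omega)\bigr)\cup\bigcup_{V\text{ free}}\bigl(\operatorname{int}V\times(t_V,t_V+\ell_V)\bigr).$$
Property (a) is clear.

For (b), take the full column $V\times[-2\rho,H_\omega]$ over each wall cell $V$. Over each free cell $V$, take the three columns
$$V\times[-2\rho,0],\qquad V\times[h_\omega,t_V],\qquad V\times[t_V+\ell_V,H_\omega].$$
All their heights are positive multiples of $2\rho$, so each column is a stack of tiles of size $\rho$. The small holes over black cells and those over white cells lie in disjoint ranges of height. Hence the side faces of each small hole are covered by the columns over the neighbouring cells. The union of all the columns is therefore exactly $B_\omega\setminus G_\omega$. Its volume is $O(\rho)$, so it consists of $O(\rho^{1-d})$ tiles.

For (c), note that $W_\omega$ vanishes for $\varepsilon\ge4A$, and $W_*$ vanishes for $\varepsilon\ge\rho$. Since $h_\omega\ge8A$ and $\ell_V\ge2\rho$,
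$$\sum_\omega W_{G_\omega}(\varepsilon)=\sum_\omega(h_\omega-2\varepsilon)W_\omega(\varepsilon)+\sum_{\omega,V}(\ell_V-2\varepsilon)W_*(\varepsilon).$$
This is the balanced function (13). Proposition 2.2, and with it Theorem A, is proved. ∎

## 7. The plane: proof of Theorem B

We measure the loss in Kneser's inequality for parallel volumes [Kn] near a saddle point of the distance function. Write $\mathsf d(x)=\operatorname{dist}(x,F)$. Choose $O$ as in (F1) and $r$ as in (F2). Let $\mathcal W_j$ be the set of words of ratio $r^j$. The sets $S_{\mathbf i}O$, for $\mathbf i\in\mathcal W_j$, are disjoint. By (F2), there is $c_0>0$ with $\#\mathcal W_j\ge c_0r^{-jD}$ for all large $j$.

**A saddle point.** Let $x_0\in F\cap O$, and let $\theta>0$ be so small that the disc $B(x_0,3\theta)$ lies in $O$. The set $F$ is perfect and totally disconnected. So it has a relatively clopen subset $F_1$ with $x_0\in F_1\subset B(x_0,\theta)$ that omits some point of $F\cap B(x_0,\theta)$.

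Let $a\in F_1$ and $b\in F\setminus F_1$ realize the distance $2\varrho<\theta$ between these two sets. The closed disc with diameter $[a,b]$ lies in $O$. It meets $F$ only in $a$ and $b$, because its other points are at distance less than $2\varrho$ from both.

Choose coordinates with $a=(-\varrho,0)$ and $b=(\varrho,0)$. Then
$$\mathsf d(x)=\varrho-|x_1|+o(|x|)\qquad(x\to0). \tag{14}$$
The upper bound comes from $a$ and $b$. For the lower bound, any nearest point $p\in F$ of $x$ approaches $\{a,b\}$ as $x\to0$, and $|p-x|\ge\varrho-\langle x,p/|p|\rangle$.

By (F1), there is also a neighbourhood of $0$ on which
$$\mathsf d(S_{\mathbf i}x)=r_{\mathbf i}\,\mathsf d(x)\qquad\text{for all words }\mathbf i. \tag{15}$$

**Comparison of two shells.** Fix $M>1$ and let $\eta>0$ be small. Put $s=\varrho-\eta$, $t=\varrho+\eta$ and $\lambda=t/s$. Define
$$A_j=\{r^js<\mathsf d\le r^jt\},\qquad A'_j=\{\lambda r^js<\mathsf d\le\lambda r^jt\}.$$
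For $x\in A'_j$ and a nearest point $p\in F$ of $x$, put $x'=p+(x-p)/\lambda$. Then $\mathsf d(x')=\mathsf d(x)/\lambda$, so the set $X_j$ of all such points $x'$ lies in $A_j$.

Nearest points $p,q$ of $x,y$ satisfy $\langle p-q,x-y\rangle\ge0$. It follows that $|x'-y'|\ge|x-y|/\lambda$. Thus $A'_j$ is a $\lambda$-Lipschitz image of $X_j$, and
$$|X_j|\ge\lambda^{-2}|A'_j| .$$

Let $R=[-\frac\eta2,\frac\eta2]\times[-M\eta,M\eta]$. By (14) and (15), if $\eta$ is small, then $S_{\mathbf i}R\subset A_j$ for all $j$ and all $\mathbf i\in\mathcal W_j$.

These rectangles do not meet $X_j$. Indeed, suppose $x'\in S_{\mathbf i}R$. Then $|x-x'|=(\lambda-1)\mathsf d(x')=O(r^j\eta)$. So (14) and (15) give $\mathsf d(x)\le r^j(\varrho+o(\eta))$, uniformly in $j$. For small $\eta$ this contradicts $\mathsf d(x)>\lambda r^js=r^j(\varrho+\eta)$.

Consequently, for all large $j$,
$$|A_j|-\lambda^{-2}|A'_j|\ge2c_0M\eta^2\,r^{j(2-D)} .$$

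Suppose that $\varepsilon^{D-2}|F_\varepsilon|$ tends to a finite limit $\mathcal M$. Divide by $r^{j(2-D)}$ and let $j\to\infty$ to get
$$\mathcal M\,(t^{2-D}-s^{2-D})(1-\lambda^{-D})\ge2c_0M\eta^2 .$$
The left side is $O(\eta^2)$, with a constant independent of $M$. Since $M$ is arbitrary, this is a contradiction. ∎
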